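# Cumulative-Gradient based Distributed Sampling at the Communication Cost of Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Distributed sampling lets networked agents draw from a posterior distribution whose potential is the sum of their private functions. A smooth, strongly convex potential on $\mathbb R^d$ with condition number $\kappa$ can be minimized with $\tilde O(\sqrt\kappa)$ exchanges of $\tilde O(d)$ bits. Known samplers pay additional factors in the dimension, the condition number, or the accuracy. This paper shows that, up to logarithms, these factors are unnecessary. We propose an algorithm that reaches total variation error $\varepsilon$ from a cold start with $O(\sqrt\kappa\,\ell^3)$ network-wide summations of $O(d\,\ell^{5/2})$ bits each, where $\ell$ is the logarithm of the problem parameters and of $1/\varepsilon$. The agents share cumulative gradients, which keeps compression noise from accumulating in the momentum. The noise enters only the position, and it is shaped to be exactly the Brownian motion that the sampler needs. The approach uses common randomness and applies to all strongly connected directed graphs. In high dimension, its number of rounds is optimal up to logarithmic factors on every undirected graph. It also yields a parallel sampler for well-conditioned targets with polylogarithmic depth and $\tilde O(d)$ function evaluations.

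## I. Introduction

We study a network of $m$ agents that must draw a sample from

$$\nu(dx)\propto e^{-F(x)}dx,\qquad F(x)\triangleq\sum_{i=1}^m f_i(x),\qquad x\in\mathbb R^d, \tag{1}$$

where only agent $i$ knows $f_i$. This is the basic task of Bayesian inference with distributed data, whose theory is much less developed than that of distributed optimization [5]. The standard benchmark takes $F$ smooth and strongly convex, with condition number $\kappa$. Minimizing such an $F$ takes $\tilde O(\sqrt\kappa)$ network-wide summations of $d$-dimensional vectors, which is optimal for gradient-type methods [3], [4]. The problem addressed here is whether sampling can be done with the same communication.

Existing approaches fall into two categories. The first distributes a Langevin or Hamiltonian chain by local steps, gossip, or compression [6]–[11]. The resulting round counts are polynomial in $d$ and $1/\varepsilon$. For example, federated Hamiltonian Monte Carlo has dimension dependence $\sqrt d$ [11], a barrier that an adaptive variant has only recently crossed [12].

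The second category runs a centralized sampler and spends one summation per gradient query. Here the high-accuracy bounds include $\tilde O(\kappa^{2/3}d^{1/3})$ [13], $\tilde O(\kappa^{1/2}d^{1/4})$ from a warm start [14], and dimension dependence $d^{1/5}$ [15]; see also [19]. For $\kappa=2$ and constant accuracy, $O_a(d^a)$ queries suffice for every $a>0$ [16]. Subpolynomial bounds beyond log-concavity are given in [17], and the question of polylogarithmic query complexity is taken up in [18]. To our knowledge, neither category has achieved $\sqrt\kappa\,\mathrm{polylog}(d\kappa/\varepsilon)$ rounds with messages of nearly linear size. Parallel Picard iteration [28], [29] has depth polylogarithmic in $d$, but every round involves the gradients at polynomially many points.

Compressing all these gradients into $\tilde O(d)$ bits creates persistent noise, and in an accelerated method this noise accumulates in the momentum. Wang and Başar [1], building on Pu [2], resolved the analogous difficulty for gradient tracking in optimization. Their agents share the cumulative gradient and feed its increments to the decision variable, so that sharing noise does not build up in the gradient estimate. We carry this idea over to sampling. There is one important difference: in [1] the remaining noise is suppressed by a decaying factor, whereas here it is kept and drives the sampler.

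The main contributions are as follows.

1. We solve (1) with $\tilde O(\sqrt\kappa)$ summations of $\tilde O(d)$ bits, with no warm start, higher-order smoothness, or similarity between agents (Theorem 2).
2. We construct a sparse Gaussian channel through which $\tilde O(d)$ numbers describe a unit of time of an arbitrarily finely discretized diffusion. These numbers can be found in polylogarithmically many rounds (Lemmas 1 and 3).
3. We prove that Hamiltonian dynamics keep their accelerated entropy contraction when a Langevin diffusion of unit strength is added to the position (Theorem 1).
4. We show that the number of rounds is optimal up to logarithmic factors (Theorem 3).
5. We obtain a zeroth-order sampler with $\tilde O(\kappa)$ rounds of $\tilde O(d)$ function values (Theorem 4).

Several ingredients come from earlier work. The ideal dynamics are the frictionless case of those in [20]. Lemma 2 is the entropy argument of Lu [21], in the time-averaged Hamiltonian form of Mitra et al. [22]. Representing noise by harmonic oscillators goes back to [23]. Compression with exactly Gaussian error was applied to Langevin sampling in [24], with communication at every step. We also use minorization [25], random rotations [26], binary indexing of partial sums [27], and Picard iteration [28], [29].

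Sec. II formulates the problem and constructs the channel. Sec. III presents the algorithm, and Sec. IV proves its guarantee. Sec. V gives the lower bound, Sec. VI treats zeroth-order sampling, and Sec. VII concludes.

**Notations:** $\|\cdot\|$ is the Euclidean norm. KL, TV and $W_2$ denote relative entropy, total variation distance and Wasserstein distance, and inside them a random variable stands for its law. The standard normal density and distribution function are $\phi$ and $\Phi$. The symbol $\tilde O$ hides powers of the logarithm $\ell$ defined below.

## II. Problem Formulation and Preliminaries

We rescale $x$ so that the smoothness constant of $F$ is one.

**Assumption 1.** $F$ is $1/\kappa$-strongly convex for some $\kappa\ge2$, and $\nabla F$ is 1-Lipschitz. Every $f_i$ is differentiable, with $\|\nabla f_i(x)\|\le G(1+\|x\|)$ for some $G\ge1$.

The local functions need not be convex.

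**Assumption 2.** The agents exchange bit strings in synchronous rounds over a strongly connected directed graph of diameter $D$. They know the graph, $\kappa$, $G$, and the accuracy $\varepsilon\in(0,1)$. They have a common source of randomness that is independent of the data. Local computation with real numbers is free.

Let $\ell$ be the least integer such that

$$P\triangleq2^\ell\ge C_0\,md\kappa G/\varepsilon,$$

where $C_0$ is a sufficiently large absolute constant.

All communication uses one operation, SUM. Each agent rounds the entries of a local vector to multiples of $\eta=P^{-20}$. The rounded vectors are added along a shortest-path tree into a root, and the total is returned along a shortest-path tree out of the root. This takes at most $2D$ rounds and uses each link at most twice. All agents obtain the same vector, with error at most $m\eta$ per entry.

The next lemma produces a Gaussian variable with a small prescribed mean while rarely looking at that mean.

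**Lemma 1.** Let $A>0$ and $p=\min\{A,1\}$. There is a random function $Y:[-A,A]\to\mathbb R$ with the following properties.

1. $Y(a)\sim\mathcal N(a,1)$ for every $a$.
2. $Y$ is a constant function outside an event of probability at most $2A$. On that event we call it *active*.
3. $0\le Y(a)-Y(b)\le(a-b)/p$ for $a\ge b$.
4. $\operatorname{Var}(Y(a)-Y(b))\le(a-b)^2/A$.

*Proof.* Let $g(y)=(1-p)\phi(|y|+A)$, so that $g(y)\le(1-p)\phi(y-a)$ whenever $|a|\le A$. Its mass $\gamma=2(1-p)\Phi(-A)$ satisfies $1-\gamma\le2A$.

With probability $\gamma$, let $Y$ be a constant drawn from $g/\gamma$. Otherwise draw $u$ uniformly from $(0,1-\gamma)$ and define $Y(a)$ by

$$\int_{-\infty}^{Y(a)}\big(\phi(y-a)-g(y)\big)\,dy=u.$$

The two cases contribute the densities $g$ and $\phi(\cdot-a)-g$, which proves 1) and 2). In the active case,

$$Y'(a)=\frac{\phi(Y-a)}{\phi(Y-a)-g(Y)}\in[1,1/p],$$

which proves 3). For $a\ge b$, parts 1) and 3) give

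$$\mathbb E(Y(a)-Y(b))^2\le\frac{a-b}{p}\,\mathbb E[Y(a)-Y(b)]=\frac{(a-b)^2}{p}.$$

Subtracting $(a-b)^2$ and using $1/p-1\le1/A$ proves 4). ∎

A *channel of range $A$* consists of independent copies $Y_1,\dots,Y_d$ and an independent Haar orthogonal matrix $O$. Let $\operatorname{clip}$ project each coordinate onto $[-A,A]$. For $a\in\mathbb R^d$, define

$$\mathcal Y(a)=O^T\big(Y_j(\operatorname{clip}(Oa)_j)\big)_{j=1}^d,\qquad \bar a=O^T\operatorname{clip}(Oa),\qquad Z(a)=\mathcal Y(a)-\bar a.$$

We say that $a$ is *clipped* if $\bar a\ne a$. Evaluating $\mathcal Y(a)$ requires only the active coordinates of $Oa$. Conditioning on $O$ and applying Lemma 1 gives, for deterministic $a,b$,

$$Z(a)\sim\mathcal N(0,I),\qquad\|\bar a-\bar b\|\le\|a-b\|,\qquad\mathbb E\|Z(a)-Z(b)\|^2\le\frac{\|a-b\|^2}{A}. \tag{2}$$

## III. The Proposed Approach

The agents simulate the process

$$S_t=\int_0^t\nabla F(X_r)\,dr,\qquad dX_t=(v-S_t)\,dt-dS_t+\sqrt2\,dB_t, \tag{3}$$

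where $v\sim\mathcal N(0,I)$, $B$ is a standard Brownian motion, and $X_0,v,B$ are independent. The cumulative gradient $S_t$ determines the momentum $V_t=v-S_t$, and its noisy increment moves the position. The generator of $(X,V)$ is the sum of a Hamiltonian generator and an overdamped Langevin generator. Hence $\nu\otimes\mathcal N(0,I)$ is invariant [20].

An *epoch* runs (3) for an independent time $t^*$ with density $2(T-t)/T^2$ on $[0,T]$, where $T=3\sqrt\kappa$. The next epoch starts from the last position, with a fresh $v$ and with $S$ reset to zero. We call this the *ideal process*.

We use the parameters

$$J=8\ell,\qquad N=2^J=P^8,\qquad \Lambda=128\,\ell^{3/2},\qquad R=11\ell.$$

Each epoch is cut into $\lceil6JT\rceil$ *windows* of equal length $\tau\le1/(6J)$. Each window is cut into $N$ *cells* of length $h=\tau/N$.

At the start of a window, the agents have a common point $x_0$, and agent $i$ holds its local cumulative gradient $s_i$. For a candidate path $x=(x_0,\dots,x_N)$ and $0\le n<N$, let

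$$y_i^n(x)=s_i+h\sum_{j<n}\nabla f_i(x_j)+\nabla f_i(x_n),\qquad y^n(x)=\sum_{i=1}^m y_i^n(x). \tag{4}$$

Thus $v-y^n(x)$ is the Euler drift of (3) on cell $n$.

To compress this drift, we split it across time scales. For $1\le k<N$, let $e(k)$ be the largest power of two dividing $k$, and set

$$k^-=k-e(k),\qquad t_k=e(k)h,\qquad I_k=[kh,\,kh+t_k].$$

Cell $n$ lies in $I_k$ exactly when $k$ is a nonzero term of the sequence $n,n^-,(n^-)^-,\dots$. Consequently, for $t$ inside cell $n$, the number $c(t)$ of intervals containing $t$ is at most $J$, and

$$\sum_{k:\,t\in I_k}(y^k-y^{k^-})=y^n-y^0. \tag{5}$$

The intervals of each of the $J$ possible lengths cover half of the window, so

$$\sum_kt_k=J\tau/2\le1/12. \tag{6}$$

Let $\lambda_k(t)=|I_k\cap[0,t]|/t_k$ and $\sigma_k=\sqrt{2t_k/J}$. From their common randomness, the agents draw the following independent objects: a channel $\mathcal Y_k$ of range $\Lambda t_k$ with rotation $O_k$ for each $k$, a Brownian bridge $\beta_k$ on each $I_k$ (extended by zero), and a Brownian motion $\beta_0$. They set

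$$\Xi(t)=\int_0^t\sqrt{2-2c(r)/J}\;d\beta_0(r)+\sqrt{2/J}\,\sum_{k\ge1}\beta_k(t).$$

Define a map $\Psi$ on paths starting at $x_0$ by

$$\begin{aligned}a_k(x)&=-\frac{t_k}{\sigma_k}\big(y^k(x)-y^{k^-}(x)\big),\\ \Psi(x)_n&=x_0+nh(v-y^0)+\Xi(nh)+\sum_k\lambda_k(nh)\,\sigma_k\,\mathcal Y_k(a_k(x)).\end{aligned} \tag{7}$$

One SUM suffices to evaluate (7). Agent $i$ contributes $y_i^0$ and, for every $k$, the active coordinates of $O_k(y_i^k-y_i^{k^-})$. We write $\hat\Psi$ for the map computed from these rounded sums.

---

**Algorithm 1: Cumulative-gradient based distributed sampling**

1. Run Nesterov's method from the origin for $O(\sqrt\kappa\,\ell)$ steps, with one SUM per gradient, to obtain $\hat x$. Draw a common point $x_0\sim\mathcal N(\hat x,I/2)$.
2. **For** each of $10\ell$ epochs, draw common $t^*$ and $v$, and set every $s_i=0$. Then, **for** each window of the epoch:
   - a) Draw $\Xi$ and the channels. Let $x^{(0)}$ be the constant path at $x_0$.
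   - b) Compute $x^{(r)}=\hat\Psi(x^{(r-1)})$ for $r=1,\dots,R$.
   - c) Update $s_i\leftarrow s_i+h\sum_{n<N}\nabla f_i(x_n^{(R)})$ and $x_0\leftarrow x_N^{(R)}$.
3. Output $x_0+P^{-2}\zeta$, with a fresh common $\zeta\sim\mathcal N(0,I)$.

The agents abort and output $0$ if a window has more than $d\Lambda$ active coordinates in total. They do the same if a number to be sent exceeds $P^{11}$ in absolute value, which is signaled by a flag in SUM.

---

**Remark 1.** The reason for sharing $s_i$ is the same as in [1]. If the agents formed the momentum by adding up the noisy increments they receive, it would carry noise of variance proportional to $t$. Balancing that noise would take friction of order one, which destroys acceleration. In Algorithm 1, the cumulative gradients are stored locally and summed afresh through $y^0$ in every window. Neither channel noise nor rounding error is ever added to them.

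**Remark 2.** The drift changes by about $\sqrt{t_k}$ per coordinate over time $t_k$, so the coordinates of $a_k$ have size about $t_k$. There are about $1/t_k$ intervals of this length per unit time. Each time scale therefore needs only $\tilde O(d)$ active coordinates, however fine it is.

## IV. Convergence Analysis

We first present two lemmas. The argument of the first is from [21], [22], and we include it to have the exact form needed. Call a function *regular* if it is smooth, bounded above and below by positive constants, and has bounded derivatives of all orders.

**Lemma 2.** Let $U$ be smooth and strongly convex on $\mathbb R^{d'}$, with bounded derivatives of every order at least two, and let $\Pi\propto e^{-U}$. Let $\ddot Q_t=-\nabla U(Q_t)$, where $Q_0$ has a regular density with respect to $\Pi$ and $\dot Q_0\sim\mathcal N(0,I)$ is independent of $Q_0$. Then $\mathcal K_t=\mathrm{KL}(Q_t\|\Pi)$ satisfies

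$$\int_0^T(T-t)(3\mathcal K_t-2\mathcal K_0)\,dt\le\tfrac12W_2^2(Q_0,\Pi).$$

*Proof.* The flow preserves $\Pi\otimes\mathcal N(0,I)$ and has bounded derivatives on bounded time intervals. Hence the relative density of $(Q_t,\dot Q_t)$ stays regular, and its relative entropy stays equal to $\mathcal K_0$.

Let $q_t$ be the Lebesgue density of $Q_t$. Let $u_t(x)$ and $\Sigma_t(x)$ be the mean and covariance of $\dot Q_t$ given $Q_t=x$. Both are smooth and bounded, with bounded derivatives in $x$. The first two velocity moments of Liouville's equation give

$$\partial_tq+\operatorname{div}(qu)=0,\qquad \alpha\triangleq\partial_tu+(u\cdot\nabla)u=-\nabla U-\operatorname{div}(q\Sigma)/q.$$

In particular, the flow $\chi_{t,s}$ of $u$ carries $q_t$ to $q_s$, and $\alpha$ grows at most linearly.

Fix $t$. By the theorems of Brenier and McCann [31, Chs. 2 and 4], the optimal map from $q_t$ to $\Pi$ is $\nabla\psi$ for a convex $\psi$. Its almost-everywhere Hessian $H$ satisfies $q_t=\Pi(\nabla\psi)\det H$. We have

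$$w(s)\triangleq\tfrac12W_2^2(q_s,\Pi)\le\tfrac12\int\|\chi_{t,s}-\nabla\psi\|^2q_t,$$

with equality at $s=t$. The right side is $C^2$ in $s$, and its second derivative at $s=t$ is

$$\mathcal A=\int\big(\|u\|^2+\langle\alpha,x-\nabla\psi\rangle\big)q_t.$$

We integrate the term containing $\operatorname{div}(q\Sigma)$ by parts. Cutoffs at infinity can be removed because $\nabla\psi\in L^2(q_t)$. The singular part of the distributional Hessian of $\psi$ is positive semidefinite, so dropping it gives an upper bound. Using also the convexity of $U$, we obtain

$$\mathcal A\le\int\big(\|u\|^2+\operatorname{tr}\Sigma-\operatorname{tr}(\Sigma H)+U(\nabla\psi)-U\big)q_t.$$

Now $\operatorname{tr}(\Sigma H)\ge d'+\log\det\Sigma+\log\det H$ and $\log\det H+U-U(\nabla\psi)=\log(q_t/\Pi)$. Therefore

$$\mathcal A\le\int\big(\|u\|^2+\operatorname{tr}\Sigma-d'-\log\det\Sigma\big)q_t-\mathcal K_t\le2(\mathcal K_0-\mathcal K_t)-\mathcal K_t.$$

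For the last step, the integrand is $2\,\mathrm{KL}(\mathcal N(u,\Sigma)\|\mathcal N(0,I))$. A Gaussian minimizes this divergence among laws with given mean and covariance, and the chain rule then gives the bound.

Thus the continuous function $w(t)-\int_0^t(t-s)(2\mathcal K_0-3\mathcal K_s)\,ds$ is touched from above, at every point, by a $C^2$ function with nonpositive second derivative there. It is therefore concave. Since $u_0=0$, the touching function at $t=0$ has slope zero. So the value at $T$ is at most $w(0)$, and $w(T)\ge0$ finishes the proof. ∎

The second lemma describes a single window. For a random path, write $\|x\|_*=\max_n(\mathbb E\|x_n\|^2)^{1/2}$.

**Lemma 3.** Fix $x_0$, $v$, the $s_i$, and $\tau\le1/(6J)$. The map $\Psi$ has a unique fixed point $x^*$, and the following hold.

(a) With $Z_k^*=Z_k(a_k(x^*))$, the process $B_t=2^{-1/2}\big(\Xi(t)+\sum_k\lambda_k(t)\sigma_kZ_k^*\big)$ is a standard Brownian motion on $[0,\tau]$.

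(b) Let $x^\circ$ be the Euler path

$$x^\circ_0=x_0,\qquad x^\circ_{n+1}=x^\circ_n+h\big(v-y^n(x^\circ)\big)+\sqrt2\,(B_{(n+1)h}-B_{nh}).$$

If $k\le N$ and no $a_j(x^*)$ with $j<k$ is clipped, then $x_n^*=x_n^\circ$ for all $n\le k$.

(c) For every $r\ge0$,

$$\|x^{(r)}-x^*\|_*\le2^{1-r}\big(\|v-y^0\|+\|\nabla F(x_0)\|+\sqrt d\big)+2P^{-11}.$$

*Proof.* The point $\Psi(x)_n$ involves only the channels $k<n$, and $a_k(x)$ involves only $x_0,\dots,x_k$. Hence $x^*$ is determined recursively.

Let $\mathcal G_k$ be generated by $\Xi$ and the first $k$ channels. Call a square-integrable path *causal* if $x_n$ is $\mathcal G_{n-1}$-measurable for all $n\ge1$. The path $x^*$ and all iterates $x^{(r)}$ are causal. For a causal path, $a_k(x)$ is $\mathcal G_{k-1}$-measurable, so (2) applies conditionally on $\mathcal G_{k-1}$.

(a) By (2), the $Z_k^*$ are independent standard Gaussian vectors, independent of $\Xi$. Adding $\lambda_k\sqrt{t_k}$ times an independent standard Gaussian vector to $\beta_k$ gives a Brownian motion that runs only during $I_k$. Therefore $\sqrt2B$ has independent centered Gaussian increments, with variance rate $(2-2c(t)/J)+2c(t)/J=2$.

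(b) Without clipping, $\mathcal Y_j(a_j(x^*))=a_j(x^*)+Z_j^*$. Substituting this in (7) and using (5) yields the Euler recursion up to index $k$.

(c) Let $x,x'$ be causal and let $\Delta=\|x-x'\|_*$. Write $a_k=a_k(x)$ and $a_k'=a_k(x')$. From (4),

$$y^k-y^{k^-}=h\sum_{k^-\le j<k}\nabla F(x_j)+\nabla F(x_k)-\nabla F(x_{k^-}), \tag{8}$$

so $\sigma_k(\mathbb E\|a_k-a_k'\|^2)^{1/2}\le3t_k\Delta$. We decompose

$$\Psi(x)_n-\Psi(x')_n=\sum_k\lambda_k\sigma_k(\bar a_k-\bar a_k')+\sum_k\lambda_k\sigma_k\big(Z_k(a_k)-Z_k(a_k')\big).$$

By (2) and (6), the first sum has $L^2$ norm at most $3\Delta\sum_kt_k\le\Delta/4$. The terms of the second sum are martingale differences, so its second moment is at most

$$\sum_k\frac{9t_k^2\Delta^2}{\Lambda t_k}\le\frac{3\Delta^2}{4\Lambda}\le\frac{\Delta^2}{16}.$$

Hence $\|\Psi(x)-\Psi(x')\|_*\le\frac12\|x-x'\|_*$.

By Lemma 1, part 3), rounding changes each rotated coordinate of $\sigma_k\mathcal Y_k$ by at most $m\eta\,t_k/\min\{\Lambda t_k,1\}\le m\eta$. Including the rounding of $y^0$, we get

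$$\|\hat\Psi(x)_n-\Psi(x)_n\|\le N\sqrt d\,m\eta\le P^{-11}.$$

It follows that $\|x^{(r)}-x^*\|_*\le2^{-r}\|x^{(0)}-x^*\|_*+2P^{-11}$.

The contraction also gives $\|x^{(0)}-x^*\|_*\le2\|\Psi(x^{(0)})-x^{(0)}\|_*$. On the constant path, $\sigma_k\|\bar a_k\|\le t_k^2\|\nabla F(x_0)\|$, and the noise in $\Psi(x^{(0)})_n$ has law $\mathcal N(0,2nhI)$. This proves (c). ∎

We can now show that the ideal process is accelerated.

**Theorem 1.** Under Assumption 1, one epoch of (3) satisfies

$$\mathrm{KL}(X_{t^*}\|\nu)\le\tfrac34\,\mathrm{KL}(X_0\|\nu).$$

*Proof.* The idea is to obtain (3) as a limit of Hamiltonian systems with convex potentials. Assume first that $F$ is smooth with bounded derivatives of every order at least two, and that $X_0$ has a regular density with respect to $\nu$.

Let $\omega_j=(2j-1)\pi/T$ and $b=2/\sqrt T$. On $\mathbb R^{d(n+1)}$, define the strongly convex potential

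$$U(z,\xi_1,\dots,\xi_n)=F\Big(z+b\sum_j\xi_j\Big)+\frac12\sum_j\omega_j^2\|\xi_j\|^2.$$

Under $\Pi\propto e^{-U}$, the point $X^n=z+b\sum_j\xi_j$ has law $\nu$. It is independent of the variables $\xi_j\sim\mathcal N(0,\omega_j^{-2}I)$, which are mutually independent.

Start the Hamiltonian flow with the $\xi_j(0)$ drawn from these laws independently of $X_0$, with $z(0)=X_0-b\sum_j\xi_j(0)$, and with standard Gaussian velocities, where $\dot z(0)=v$. Then $\mathcal K_0=\mathrm{KL}(X_0\|\nu)$. Transporting only $z$ and applying Talagrand's inequality [31, Ch. 9] gives

$$W_2^2(Q_0,\Pi)\le W_2^2(X_0,\nu)\le2\kappa\mathcal K_0.$$

By data processing, convexity of KL, and Lemma 2,

$$\mathrm{KL}(X^n_{t^*}\|\nu)\le\int_0^T\frac{2(T-t)}{T^2}\mathcal K_t\,dt\le\Big(\frac23+\frac{2\kappa}{3T^2}\Big)\mathcal K_0\le\frac34\mathcal K_0. \tag{9}$$

The equations of motion are $\ddot z=-\nabla F(X^n)$ and $\ddot\xi_j=-\omega_j^2\xi_j-b\nabla F(X^n)$. Variation of constants gives

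$$X^n_t=X_0+tv+\mathcal W^n_t-\int_0^t\big(t-r+\Gamma_n(t-r)\big)\nabla F(X^n_r)\,dr, \tag{10}$$

where

$$\Gamma_n(t)=\frac4\pi\sum_{j\le n}\frac{\sin\omega_jt}{2j-1},\qquad \mathcal W^n_t=b\sum_{j\le n}\Big[(\cos\omega_jt-1)\xi_j(0)+\frac{\sin\omega_jt}{\omega_j}\dot\xi_j(0)\Big].$$

The function $\Gamma_n$ is a partial sum of the sine series of the constant 1, so $\Gamma_n\to1$ in $L^2(0,T)$. Since $\sum_j\omega_j^{-2}<\infty$, the Gaussian variables $\mathcal W^n_t$ converge in mean square, uniformly in $t$. For $t,r\in[0,T]$, each coordinate of $\mathcal W^n_t-\mathcal W^n_r$ has variance

$$2b^2\sum_{j\le n}\frac{1-\cos\omega_j(t-r)}{\omega_j^2}=2\int_0^{|t-r|}\Gamma_n\;\longrightarrow\;2|t-r|.$$

The limit is therefore $\sqrt2B$, for a Brownian motion $B$ independent of $(X_0,v)$.

Equation (3) is exactly (10) with $\Gamma_n$ replaced by $1$ and $\mathcal W^n$ by $\sqrt2B$. By the Cauchy–Schwarz inequality, $\Delta_n(t)=\mathbb E\|X^n_t-X_t\|^2$ satisfies $\Delta_n(t)\le o(1)+C\int_0^t\Delta_n$ uniformly on $[0,T]$, with $C$ independent of $n$. Gronwall's inequality gives $X^n_{t^*}\to X_{t^*}$ in law. Lower semicontinuity of KL carries (9) to the limit.

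It remains to remove the extra regularity. Convolving $F$ with a symmetric mollifier preserves both of its constants and approximates $F$ and $\nabla F$ uniformly. If we keep the regular relative density fixed up to normalization, the initial entropies converge and the final laws converge weakly. Joint lower semicontinuity of KL gives the claim for general $F$. Finally, truncation and mollification approximate any density of finite entropy by regular ones, both in $L^1(\nu)$ and in entropy. Lower semicontinuity applies once more. ∎

The main result follows.

**Theorem 2.** Under Assumptions 1 and 2, all agents in Algorithm 1 output the same point, and its law is within total variation distance $\varepsilon$ of $\nu$. On every execution, the algorithm makes $O(\sqrt\kappa\,\ell^3)$ calls to SUM, with messages of $O(d\,\ell^{5/2})$ bits. Hence it uses

$$O(D\sqrt\kappa\,\ell^3)\ \text{rounds}\qquad\text{and}\qquad O(d\sqrt\kappa\,\ell^{11/2})\ \text{bits per link in total}.$$

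*Proof.* There are $n_w=10\ell\lceil6JT\rceil=O(\sqrt\kappa\,\ell^2)$ windows, each with $R$ calls to SUM. By the abort rule, each message has at most $d+d\Lambda$ entries of $O(\ell)$ bits. This proves the communication bounds.

We divide the proof of accuracy into four steps. Step I treats the ideal process, and Step II compares the algorithm with it up to a stopping time. Step III shows that stopping is unlikely. Step IV combines the estimates and accounts for the abort rule, which we ignore until then.

Put $M=8\sqrt{d\ell}$ and $\delta=P^{-4}$, and let $\mathcal T=10\ell T$ be the bound on the total simulated time. For $C_0$ large, each of $n_w$, $1+\mathcal T$, $12M$ and $R+1$ is at most $P$. There are at most $P^9$ cells, and $h\le P^{-8}$.

*Step I: Initialization and the ideal process.*

Let $F^*=\min F$. By [30, Prop. 4], after $k$ steps with gradient errors of norm at most $\epsilon_g$, Nesterov's method satisfies

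$$\sqrt{F(\hat x)-F^*}\le(1-\kappa^{-1/2})^{k/2}\sqrt{2(F(0)-F^*)}+3\kappa\epsilon_g.$$

Here $F(0)-F^*\le\kappa m^2G^2/2$ and $\epsilon_g\le m\sqrt d\,\eta$. So $O(\sqrt\kappa\,\ell)$ steps give $F(\hat x)\le F^*+1$. The same bound keeps all iterates within norm $P^2$, so this phase does not abort.

Smoothness gives $\|\nabla F(\hat x)\|^2\le2$, and hence $F(x)\le F^*+2+\|x-\hat x\|^2$. Strong convexity gives $\int e^{-F}\le e^{-F^*}(2\pi\kappa)^{d/2}$. The initial point $X_0\sim\mathcal N(\hat x,I/2)$ therefore satisfies

$$\operatorname{law}(X_0)\le e^2(2\kappa)^{d/2}\,\nu\le e^{d\ell}\,\nu. \tag{11}$$

By Theorem 1, the end point $X_{\rm end}$ of the ideal process has relative entropy at most $(3/4)^{10\ell}d\ell\le P^{-2}$. Pinsker's inequality gives

$$\mathrm{TV}(X_{\rm end},\nu)\le1/P. \tag{12}$$

From here until Step IV, we condition on the epoch lengths.

Smoothness gives $e^{-F(x)+\langle u,\nabla F(x)\rangle}\le e^{-F(x-u)+\|u\|^2/2}$, so $\mathbb E_\nu e^{\langle u,\nabla F\rangle}\le e^{\|u\|^2/2}$. Averaging over $u\sim\mathcal N(0,I/2)$ yields $\mathbb E_\nu e^{\|\nabla F\|^2/4}\le2^{d/2}$. A standard Gaussian vector obeys the same bound. By invariance and (11), at every fixed time,

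$$\mathbb P\big(\max\{\|V_t\|,\|\nabla F(X_t)\|\}>M\big)\le2e^{d\ell}2^{d/2}e^{-16d\ell}\le2P^{-20}. \tag{13}$$

*Step II: Comparison up to a stopping time.*

Apply Lemma 3 in each window, conditionally on the past. Concatenate the resulting Brownian motions into one process $B$.

Let $\mathcal F_t$ be generated by $X_0$, the velocities $v$ of all epochs, all randomness of the windows completed by time $t$, and $B$ up to time $t$. By Lemma 3(a), $B$ is an $\mathcal F_t$-Brownian motion.

On cell $n$ of a window, let $b_t=v-y^n(x^\circ)$. This drift is adapted. Define

$$\tilde X_t=X_0+\int_0^tb_r\,dr+\sqrt2B_t,\qquad\tilde V_t=v-\int_{t_0}^t\nabla F(\tilde X_r)\,dr,\qquad e_t=b_t-\tilde V_t+\nabla F(\tilde X_t),$$

where $t_0$ and $v$ are the starting time and velocity of the current epoch. At a grid point, $x^\circ-\tilde X$ equals the sum of the errors $x_N^{(R)}-x_N^\circ$ of the earlier windows.

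Call a window *accurate* if $\max_n\|x^{(R)}_n-x_n^\circ\|\le\delta$. A *block* is a dyadic subinterval of a window with length at least $h$. Let $\theta$ be the first time $t$ at which one of the following occurs, with $\theta=\infty$ if none does:

- (E1) $t$ is the left end of a cell and $\max\{\|\tilde V_t\|,\|\nabla F(\tilde X_t)\|\}>M$.
- (E2) $\|B_t-B_r\|\ge M\sqrt{r'-r}$ for a block $[r,r']$ containing $t$.
- (E3) $t$ is the right end of an inaccurate window.

We claim that

$$\|b_t\|\le3M\quad\text{and}\quad\|e_t\|\le2P^{-2}\qquad\text{for }t<\theta. \tag{14}$$

We argue by induction over cells. Before $\theta$, every gradient in $b_t$, including those stored in the $s_i$, is evaluated within $n_w\delta$ of the value of $\tilde X$ at the corresponding grid point. On a cell where $\|b\|\le3M$, the path $\tilde X$ moves by at most $3Mh+\sqrt2M\sqrt h\le5M\sqrt h$ before $\theta$. So at the left end of the current cell,

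$$\|e_t\|\le(1+\mathcal T)(n_w\delta+5M\sqrt h)\le2P^{-2}.$$

Since (E1) has not occurred, $\|b\|\le3M$ on this cell. The same estimate of $e_t$ then holds along the cell until $\theta$. This proves (14).

Let $(X',V')$ solve the ideal equations with $B$ replaced by

$$B_t'=B_t+2^{-1/2}\int_0^te_r\mathbf 1_{\{r<\theta\}}\,dr.$$

By pathwise uniqueness, $(X',V')=(\tilde X,\tilde V)$ up to and including time $\theta$. The added drift is bounded and adapted. By Girsanov's theorem and data processing, the relative entropy of the path $(X',V')$ with respect to the ideal path is at most $\frac14\mathcal T(2P^{-2})^2\le P^{-3}$. Hence

$$\mathrm{TV}\big((X',V'),(X,V)\big)\le1/P. \tag{15}$$

*Step III: Probability of stopping.*

We bound the probabilities of four events.

Let $\mathcal B_1$ be the event that $\|V'\|$ or $\|\nabla F(X')\|$ exceeds $M$ at the left end of some cell. By (13) and (15), $\mathbb P(\mathcal B_1)\le1/P+2P^{-11}$.

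Let $\mathcal B_2$ be the event that (E2) occurs at some time. Apply Doob's inequality to $\exp(\|B_t-B_r\|^2/(4(r'-r)))$. Each block contributes at most $2^{d/2}e^{-M^2/4}\le P^{-20}$, so $\mathbb P(\mathcal B_2)\le2P^{-11}$.

Let $\mathcal B_3$ be the event that, for some $k$ in some window,

$$\|O_ka_k(x^*)\|_\infty>4\sqrt{\ell/d}\;\|a_k(x^*)\|.$$

The matrix $O_k$ is independent of $a_k(x^*)$. A coordinate of a uniform unit vector exceeds $s$ in absolute value with probability at most $2e^{-ds^2/2}$. Hence $\mathbb P(\mathcal B_3)\le2dP^9e^{-8\ell}\le1/P$.

Let $\mathcal B_4$ be the event that $\max_n\|x_n^{(R)}-x_n^*\|>\delta$ in some window that starts before $\theta$. At the start of such a window, $\|v-y^0\|\le3M$ and $\|\nabla F(x_0)\|\le2M$. Conditionally on the past, Lemma 3(c) gives

$$\|x^{(r)}-x^*\|_*\le2^{-r}P+2P^{-11}. \tag{16}$$

For $r=R$ this is at most $P^{-9}$. Markov's inequality gives $\mathbb P(\mathcal B_4)\le P^9P^{-18}/\delta^2=1/P$.

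Suppose that none of the four events occurs. Then neither (E1) nor (E2) can trigger $\theta$. Consider a window that ends at or before $\theta$, and suppose that $k$ is the first index for which $a_k(x^*)$ is clipped. By Lemma 3(b), $a_k(x^*)=a_k(x^\circ)$. The interval $[k^-h,kh]$ is a block, and $t_k\le1/96$. Thus (8) and (14) give

$$\|y^k(x^\circ)-y^{k^-}(x^\circ)\|\le2Mt_k+3Mt_k+\sqrt2M\sqrt{t_k}\le2M\sqrt{t_k}.$$

Therefore $\|a_k(x^*)\|\le\sqrt{2J}\,Mt_k=32\ell\sqrt d\,t_k$. Outside $\mathcal B_3$, this implies $\|O_ka_k(x^*)\|_\infty\le\Lambda t_k$, which contradicts clipping.

So nothing is clipped, and $x^*=x^\circ$ in this window. Outside $\mathcal B_4$, the window is accurate, and (E3) cannot trigger $\theta$ either. We conclude that, with probability at least $1-4/P$, we have $\theta=\infty$ and $x^*=x^\circ$ in every window.

*Step IV: Combining the estimates.*

When $\theta=\infty$, the last point $x_0$ of the algorithm is within $n_w\delta\le P^{-3}$ of $X'_{\rm end}$. Two Gaussians with covariance $P^{-4}I$ and means this close have TV distance at most $1/P$. Hence

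$$\mathrm{TV}\big(x_0+P^{-2}\zeta,\;X'_{\rm end}+P^{-2}\zeta\big)\le5/P.$$

Now use (15), average over the epoch lengths, and use (12). The output is then within $7/P$ of $\nu*\mathcal N(0,P^{-4}I)$.

Since $\mathbb E_\nu\nabla F=0$, we have $\mathbb E_\nu[F(x+u)-F(x)]\le\|u\|^2/2$. By Pinsker's inequality, translating $\nu$ by $u$ changes it by at most $\|u\|/2$ in TV. So the convolution is within $1/P$ of $\nu$.

It remains to bound the probability of aborting. The number of active coordinates in a window is a sum of independent indicators. By Lemma 1 and (6), its mean is at most $2d\Lambda\sum_kt_k\le d\Lambda/6$. By Chernoff's bound, it exceeds $d\Lambda$ in some window with probability at most $n_w2^{-d\Lambda}\le1/P$.

On the good event of Step III, strong convexity gives $\|x_n^*\|\le\kappa(2M+mG)\le P^2$ for $n<N$. By (16) and Markov's inequality, all $x_n^{(r)}$ are within $P^7$ of $x_n^*$, except with additional probability at most $4(R+1)P^{-3}\le1/P$. The growth bound in Assumption 1 then keeps every transmitted number below $P^{11}$.

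The total error is at most $10/P\le\varepsilon$, since the failure of the good event has already been counted. ∎

**Remark 3.** In federated learning the graph is a star, so $D\le2$. For fixed $\kappa$, $m$ and $\varepsilon$, and $G$ polynomial in $d$, Theorem 2 gives $O(\log^3d)$ rounds. Distributing the sampler of [16] gives $O_a(d^a)$ rounds when $\kappa=2$. Compared with distributing the sampler of [14], Theorem 2 removes both the factor $d^{1/4}$ and the warm start.

## V. Optimality of the Number of Rounds

We now check that the factor $D\sqrt\kappa$ is necessary. The construction uses the alternating chain of [3], [4]. Because our algorithm is not a span method, we combine that chain with pointer chasing.

In pointer chasing, Alice holds $g_A:[n]\to[n]$ and Bob holds $g_B:[n]\to[n]$, where $[n]=\{1,\dots,n\}$. Set $z_0=1$, and let $z_t=g_A(z_{t-1})$ for odd $t$ and $z_t=g_B(z_{t-1})$ for even $t$. By the theorem of Nisan and Wigderson [32], a public-coin protocol with at most $K/2$ messages that finds $z_K$ with probability at least $2/3$ must send $\Omega(n/K^2)-O(K\log n)$ bits.

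**Theorem 3.** There are absolute constants $c,\kappa_0>0$ such that the following holds. Let $\kappa\ge\kappa_0$, $d\ge\kappa^2$ and $G\ge40\sqrt{\kappa d}$. Consider a connected undirected graph of diameter $D$, in which the links leaving each agent have total capacity at most $2^{cd^{1/4}}/m$ bits per round. Any protocol that gives every agent a sample within TV distance $1/10$ of $\nu$, on all instances satisfying Assumption 1, needs at least $cD\sqrt\kappa$ rounds.

*Proof.* Let $\alpha=2/(\kappa-1)$, $K=\lfloor(8\alpha)^{-1/2}\rfloor$, $\gamma=1/(8K)$ and $p=\lfloor d/(K+1)\rfloor$. By Hoeffding's inequality for random sign vectors, there are unit vectors $u_1,\dots,u_n\in\mathbb R^p$ with $|\langle u_i,u_j\rangle|\le\gamma$ for $i\ne j$, where

$$n=\lfloor e^{\gamma^2p/4}\rfloor\ge2^{\Omega(d^{1/4})}.$$

Write $x=(x_0,\dots,x_K)$ in blocks of dimension $p$. Any leftover coordinates enter only through $\|x\|^2$ below. Define the convex set

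$$C_A=\{x:\langle u_j,x_{t-1}\rangle-\langle u_{g_A(j)},x_t\rangle\le2\gamma\ \text{ for all }j\in[n]\text{ and odd }t\in[K]\},$$

and define $C_B$ in the same way with $g_B$ and even $t$.

Define numbers backwards from $w_K=1/2$ by

$$\vartheta_t=\alpha\sum_{r=t}^Kw_r,\qquad w_{t-1}=w_t+2\gamma+2\vartheta_t.$$

By induction, $1/2\le w_t\le1/2+K(2\gamma+2\alpha K)\le1$. Let

$$H(x)=\frac\alpha2\|x\|^2-\vartheta_0\langle u_1,x_0\rangle+\frac12\operatorname{dist}^2(x,C_A)+\frac12\operatorname{dist}^2(x,C_B).$$

This function is $\alpha$-strongly convex and $(2+\alpha)$-smooth.

We claim that its minimizer is $x^\dagger=(w_tu_{z_t})_{t=0}^K$. Project $x^\dagger$ onto the larger set defined by only those constraints of $C_A$ with $j=z_{t-1}$. For each odd $t$, this lowers $w_{t-1}$ by $\vartheta_t$ and raises $w_t$ by $\vartheta_t$. All coefficients stay in $[1/2,1]$, so near-orthogonality implies the remaining constraints. This point is therefore the projection onto $C_A$. The same argument applies to $C_B$. Block $t$ of $\nabla H(x^\dagger)$ is then $(\alpha w_t+\vartheta_{t+1}-\vartheta_t)u_{z_t}=0$, where $\vartheta_{K+1}=0$. This proves the claim.

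Let $\rho=40\sqrt{\kappa d}$ and $F(x)=\rho^2H(x/\rho)/(2+\alpha)$. Choose two agents at distance $D$. Give the first three terms to one of them, the last term to the other, and zero to everyone else. Then Assumption 1 holds.

For $X\sim\nu$, integration by parts and strong convexity give $\mathbb E\|X-\rho x^\dagger\|^2\le\kappa d$. So $\|X/\rho-x^\dagger\|<1/8$ with probability at least $0.96$. On this event, $z_K$ is the unique maximizer of $j\mapsto\langle u_j,X_K\rangle$. The output of the protocol thus reveals $z_K$ with probability at least $0.86$.

Suppose that the protocol uses $r<cD\sqrt\kappa$ rounds. Alice and Bob play the two chosen agents, and both simulate the remaining agents with public coins. A message from one chosen agent cannot affect the messages of the other until $D$ rounds later. It therefore suffices that, after every $D$ rounds, they exchange everything that their agents have sent.

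This solves pointer chasing with at most $2\lceil r/D\rceil+1\le K/2$ messages and $O(\sqrt\kappa\,2^{cd^{1/4}}+\log n)$ bits. For small $c$ and large $\kappa_0$, this contradicts [32]. ∎

## VI. Extension to Parallel Zeroth-Order Sampling

Suppose now that a single user can evaluate $F$, but not its gradient, at many points in parallel. Random-walk Metropolis needs $\tilde O(\kappa d)$ sequential evaluations [33]. Parallel variants are studied in [34], [35], and Picard maps reduce the dimension dependence of the depth to $\sqrt d$ [34]. The sparse channel makes this dependence polylogarithmic while keeping $\tilde O(\kappa d)$ evaluations in total. Convexity is not needed.

**Theorem 4.** Let $\nabla F$ be 1-Lipschitz, and let $\nu$ satisfy the log-Sobolev inequality $\mathrm{KL}(q\|\nu)\le\frac\kappa2\mathbb E_q\|\nabla\log(q/\nu)\|^2$ with $\kappa\ge2$. Let $\ell$ be an integer with $P=2^\ell\ge C_0d\kappa^2/\varepsilon$, and suppose that an initial point with law at most $e^{d\ell}\nu$ is available. Then $O(\kappa\ell^3)$ rounds of $O(d\,\ell^{3/2})$ evaluations of $F$ produce a sample within TV distance $\varepsilon$ of $\nu$.

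For $1/\kappa$-strongly convex $F$ with a known approximate minimizer, (11) supplies the initial point.

*Proof.* Run steps 2 and 3 of Algorithm 1 with $m=1$, $v=0$ and $y^n(x)=\nabla F(x_n)$. Use one epoch of fixed length $\mathcal T=2\kappa\ell$, cut into $n_w=\lceil6J\mathcal T\rceil\le P$ windows. Abort only when too many coordinates are active.

The ideal process is now the overdamped Langevin diffusion. By the log-Sobolev inequality, its final relative entropy is at most $e^{-2\mathcal T/\kappa}d\ell\le P^{-2}$, so (12) holds.

Every number needed in (7) is a directional derivative of $F$, or a difference of two. Forward differences with step $\eta$ compute it to accuracy $\eta$ from at most four values of $F$. This replaces SUM and preserves causality, and all evaluations for one application of $\hat\Psi$ can be made in parallel.

Lemma 3, the tail bound (13), and Steps II–IV of Theorem 2 now apply with the momentum and cumulative terms deleted. Apart from the bound on transmitted magnitudes, which is no longer needed, those arguments did not use convexity. There are $n_wR=O(\kappa\ell^3)$ rounds, each with at most $4(d+d\Lambda)$ evaluations. ∎

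## VII. Conclusions

Up to logarithmic factors, a smooth and strongly log-concave distribution can be sampled over a network with the communication that accelerated gradient descent uses to find its mode. The round complexity is $\tilde\Theta(D\sqrt\kappa)$ in the regime of Theorem 3, and messages of $\tilde O(d)$ bits attain it. Sharing cumulative gradients keeps compression noise out of the momentum, while the sparse channel turns that noise into the diffusion of the sampler.

The result has limitations. It assumes common randomness, and the lower bound concerns rounds rather than total bits. The number of local gradient evaluations is polynomial in $P$, with a large exponent that we have not optimized, so the algorithm does not improve gradient query bounds. We report no numerical experiments. Reducing the local work and finding the exact logarithmic factors remain open.
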